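\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\numberwithin{equation}{section}

\calclayout

\title[Binomial Coefficients, Multiplicity, and Transcendentality]{Binomial Coefficients, Multiplicity, and Transcendentality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N(t)$ be the number of times an integer $t\geq2$ occurs in Pascal's triangle. Singmaster conjectured that $N$ is bounded, but all unconditional estimates so far have the form $(\log t)^{1-o(1)}$. We prove that $N(t)=O(\sqrt{\log t})$. This is the first unconditional power saving, and it is stronger than the bound $O((\log t)^{2/3+\varepsilon})$ that Abbott, Erd\H{o}s, and Hanson derived from Cram\'er's conjecture in 1974. We also show that every $t\geq 2$ occurs $O((\log X)^{5/3+\varepsilon})$ times in the first $X$ rows.
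\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For an integer $t\geq2$, let $N(t)$ be the number of pairs of integers $0\leq k\leq n$ with $\binom{n}{k}=t$. The study of this multiplicity begins with an observation made in 1971.

\begin{thm}[Singmaster \cite{S1}]
$N(t)=O(\log t)$.
\end{thm}

In the same note, Singmaster proposed that far more is true.

\begin{conj}[Singmaster]\label{SingConj}
There exists $C$ such that $N(t)\leq C$ for all $t\geq2$.
\end{conj}

The largest known value is $N(3003)=8$, and $N(t)\geq6$ for infinitely many $t$ \cite{Lind, S2}. The first progress on the upper bound came from the distribution of primes.

\begin{thm}[Abbott--Erd\H{o}s--Hanson \cite{AEH}]\label{AEHthm}
As $t\to\infty$, $N(t)=O(\log t/\log\log t)$. If Cram\'er's conjecture on gaps between primes holds, then $N(t)=O_\varepsilon((\log t)^{2/3+\varepsilon})$ for every $\varepsilon>0$.
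\end{thm}

Kane sharpened the unconditional estimate twice \cite{K1, K2}. His second bound,
\begin{equation*}
N(t)=O\left(\frac{\log t\,\log\log\log t}{(\log\log t)^3}\right),
\end{equation*}
has been the record since 2007. It saves only a power of $\log\log t$, so the following problem has been open since \cite{AEH}.

\begin{qtn}\label{MainQ}
Is there $\delta>0$ such that $N(t)=O((\log t)^{1-\delta})$? In particular, does the second bound in Theorem \ref{AEHthm} hold without Cram\'er's conjecture?
\end{qtn}

In this paper, we answer both parts of Question \ref{MainQ} affirmatively, with the smaller exponent $1/2$. We do not prove Conjecture \ref{SingConj}, which remains open.

\subsection{Main results}

Our first main theorem is as follows.

\begin{thm}\label{main1}
There is an absolute constant $C$ such that
\begin{equation*}
N(t)\leq C\sqrt{\log t}
\end{equation*}
for every integer $t\geq2$.
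\end{thm}

Each column $k\geq1$ of the triangle contains $t$ at most once, so the columns $k<\sqrt{\log t}$ cause no difficulty. Theorem \ref{main1} therefore follows from our second main theorem, which shows that the occurrences of $t$ thin out beyond that point.

\begin{thm}\label{main2}
There is an absolute constant $C$ with the following property. For every integer $t\geq2$ and every real $K\geq\sqrt{\log t}$, the number of pairs $(n,k)$ with $\binom{n}{k}=t$ and $K\leq k\leq n/2$ is at most
\begin{equation*}
C\,\frac{\log t}{K}\,\log\left(\frac{3K^2}{\log t}\right).
\end{equation*}
\end{thm}

Let us place these statements among other related work. Matom\"aki, Radziwi{\l}{\l}, Shao, Tao, and Ter\"av\"ainen \cite{MRSTT} proved Conjecture \ref{SingConj} in the interior of the triangle (Theorem \ref{interior} below). Their region corresponds to $k\geq \log t/(\log\log t)^{3/2-\varepsilon}$, and they identify the smaller values of $k$ as the main obstacle to a better bound on $N(t)$. We use their theorem for $k>\log t/\log\log t$. King and Williams \cite{KW} bounded $N(t)$ when $t$ has a proportionately large prime power factor. Leshem and Sayag \cite{LS} applied the determinant method to a different question, namely how many integers up to a given size are repeated nontrivially. Finally, for the equation $n(n-1)\cdots(n-k+1)=t$, without the factor $k!$, the bound $O(\sqrt{\log t})$ is Theorem 4 of \cite{AEH}.

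\subsection{Level curves and Bombieri--Pila}

Our strategy comes from the work of Jeon and Oh \cite{JO} on the number of Dehn fillings of a hyperbolic $3$-manifold with a given volume. They regard these fillings as lattice points on a level curve of the Neumann--Zagier volume function. They cover the points by algebraic curves, using the determinant method of Bombieri and Pila \cite{BP}, and then play the algebraic curves against the transcendence of the volume function.

We apply this scheme to the level curves $\binom{y}{x}=t$. These curves were already studied by Kane \cite{K1, K2}, who estimated the high derivatives of $y$ as a function of $x$. In effect, he compared them with graphs of polynomials, that is, with algebraic curves of degree one in $y$.

The scheme needs two changes in our setting. First, a lattice point with $x=k$ has height about $kt^{1/k}$, so a bound by a small power of the height, as in \cite{JO}, is of little use. We therefore take a single auxiliary curve whose degrees grow with $t$. Second, once the degrees grow, qualitative transcendence is not enough, and we need a sharp bound for the number of intersection points. We obtain it by building a complex analytic model of the level curve on which $y$ winds many times around the origin.

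\subsection{Application}

Let $N(t;X)$ be the number of occurrences of $t$ in the rows $n\leq X$. The theorem of \cite{MRSTT} implies $N(t;X)=O_\varepsilon(\exp((\log X)^{2/3+\varepsilon}))$. We reduce this to a power of $\log X$.

\begin{cor}\label{rows}
For every $\varepsilon>0$, there is a constant $C_\varepsilon$ such that
\begin{equation*}
N(t;X)\leq C_\varepsilon(\log X)^{5/3+\varepsilon}
\end{equation*}
for all $t\geq2$ and $X\geq3$.
\end{cor}

\subsection{Outline of the paper}

Section \ref{prel} recalls the theorem of \cite{MRSTT} and three standard lemmas. In Section \ref{level}, we construct the model of the level curve, and in Section \ref{trans}, we bound its intersections with algebraic curves. Section \ref{proofs} counts lattice points on the model and deduces the results stated above. Section \ref{example} gives an example showing that the counting theorem is nearly optimal.

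\section{Preliminaries}\label{prel}

\subsection{Solutions and the interior of the triangle}

Throughout, $t\geq2$ is an integer and $L:=\log t$. Implied constants are absolute unless a subscript says otherwise. By a \textit{solution}, we mean a pair of integers $(n,k)$ with
\begin{equation*}
\binom{n}{k}=t\quad\text{and}\quad 1\leq k\leq n/2.
\end{equation*}
By symmetry, $N(t)$ is at most twice the number of solutions. Since $\binom{n}{k}$ is strictly increasing in $n\geq k$, a solution is determined by $k$. Every solution satisfies the elementary inequalities
\begin{equation}\label{size}
2^k\leq\left(\frac{n}{k}\right)^k\leq t\leq\left(\frac{en}{k}\right)^k\quad\text{and}\quad t\leq n^k.
\end{equation}

The only deep result that we quote is the following.

\begin{thm}[\cite{MRSTT}, Theorem 1.3]\label{interior}
Let $0<\varepsilon<1$, and let $t$ be sufficiently large in terms of $\varepsilon$. Then at most two solutions satisfy $k\geq\exp((\log n)^{2/3+\varepsilon})$.
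\end{thm}

For $x\in\mathbb{C}$ and an integer $m\geq0$, we write $\binom{x}{m}$ for the polynomial $x(x-1)\cdots(x-m+1)/m!$. It takes integer values on $\mathbb{Z}$.

\subsection{Three analytic lemmas}

The lemmas below are standard, and we include their short proofs. The first is the analytic half of the determinant method, in the form used by Laurent \cite{Lau}.

\begin{lem}\label{detlem}
Let $f_1,\dots,f_D$ be holomorphic near the closed disc $|w-c|\leq2r$, with $|f_\mu|\leq B$ on that disc. If $|w_\nu-c|\leq r$ for $1\leq\nu\leq D$, then
\begin{equation*}
\left|\det\big(f_\mu(w_\nu)\big)_{\mu,\nu}\right|\leq D!\,B^D\,2^{-D(D-1)/2}.
\end{equation*}
\end{lem}

\begin{proof}
The function $F(s):=\det\big(f_\mu(c+s(w_\nu-c))\big)$ is holomorphic near the disc $|s|\leq2$ and is bounded by $D!B^D$ on it. Expand each $f_\mu$ in its Taylor series at $c$. By multilinearity, $F(s)$ is a sum of constant multiples of the terms
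\begin{equation*}
s^{e_1+\cdots+e_D}\det\big((w_\nu-c)^{e_\mu}\big),\qquad e_1,\dots,e_D\geq0.
\end{equation*}
Such a term vanishes unless the $e_\mu$ are distinct. So $F$ vanishes to order at least $D(D-1)/2$ at $0$, and the Schwarz lemma gives the stated bound for $|F(1)|$.
\end{proof}

The second lemma bounds a polynomial by its values at well-separated points.

\begin{lem}\label{lagrange}
Let $\sigma>0$, and let $z_0,\dots,z_{a-1}\in\mathbb{C}$ satisfy $|z_m-z_l|\geq\sigma|m-l|$ for all $m,l$. If $p$ is a polynomial of degree less than $a$ and $|z-z_m|\leq R$ for all $m$, then
\begin{equation*}
|p(z)|\leq\frac{(2R/\sigma)^{a-1}}{(a-1)!}\,\max_m|p(z_m)|.
\end{equation*}
\end{lem}

\begin{proof}
This follows from the Lagrange interpolation formula, because
\begin{equation*}
\sum_{m=0}^{a-1}\prod_{l\neq m}\frac{|z-z_l|}{|z_m-z_l|}\leq\sum_{m=0}^{a-1}\frac{(R/\sigma)^{a-1}}{m!\,(a-1-m)!}=\frac{(2R/\sigma)^{a-1}}{(a-1)!}.\qedhere
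\end{equation*}
\end{proof}

The third is a version of Jensen's inequality.

\begin{lem}\label{jensen}
Let $\Omega\subset\mathbb{C}$ be a bounded simply connected domain and $\mathcal{C}\subset\Omega$ be compact. There is a constant $c=c(\Omega,\mathcal{C})$ such that every bounded holomorphic function $g$ on $\Omega$ with $\max_{\mathcal{C}}|g|>0$ has at most
\begin{equation*}
c\,\log\frac{\sup_\Omega|g|}{\max_{\mathcal{C}}|g|}
\end{equation*}
zeros in $\mathcal{C}$.
\end{lem}

\begin{proof}
By the Riemann mapping theorem, we may take $\Omega$ to be the unit disc. By compactness, there is $\rho\in(0,1)$ such that $|z-z'|\leq\rho\,|1-\overline{z'}z|$ for all $z,z'\in\mathcal{C}$. Suppose $g$ has $r$ zeros in $\mathcal{C}$. Dividing $g$ by the Blaschke product with these zeros and applying the maximum principle, we get $\max_{\mathcal{C}}|g|\leq\rho^r\sup_\Omega|g|$. So $c=1/\log(1/\rho)$ works.
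\end{proof}

\section{A model of the level curve}\label{level}

Consider the solutions with $K/2<k\leq K$, and put $h:=L/K$. By \eqref{size}, they satisfy $\log(n/K)=hK/k+O(1)$. Hence, in the coordinates $(z,w)$ defined by
\begin{equation*}
k=Kz,\qquad n=Ke^{hw},
\end{equation*}
they lie close to the hyperbola $zw=1$. In this section, we show that they lie \textit{exactly} on a small holomorphic perturbation of the hyperbola.

For the rest of the paper, we fix
\begin{equation*}
\Omega:=\left\{w\in\mathbb{C}:\tfrac14<\textnormal{Re}(w)<3,\ |\textnormal{Im}(w)|<301\right\},\quad I:=\left[\tfrac{9}{10},\tfrac{21}{10}\right],\quad\eta:=10^{-6}.
\end{equation*}

\begin{dfn}
A holomorphic function $\phi$ on $\Omega$ is \textit{admissible} if $|\phi(w)-1/w|\leq\eta$ for all $w\in\Omega$.
\end{dfn}

Note that an admissible function satisfies $|\phi|\leq5$ on $\Omega$.

\begin{prop}\label{model}
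There is an absolute constant $h_0$ with the following property. Let $K>0$, and suppose $h:=L/K$ satisfies $h_0\leq h\leq K$. Then there is an admissible $\phi$ such that every solution with $K/2<k\leq K$ has the form
\begin{equation*}
k=K\phi(w),\qquad n=Ke^{hw}
\end{equation*}
for some $w\in I$.
\end{prop}

The usual extension of the binomial coefficient by gamma functions is not suitable here. As $w$ moves in $\Omega$, the variable $y=Ke^{hw}$ crosses the negative real axis many times, and $\Gamma(y+1)/\Gamma(y-x+1)$ has poles there when $x\notin\mathbb{Z}$. However, we only need an extension that is correct at the integers $x\leq K$. A truncated Newton series provides one.

\begin{lem}\label{newton}
Let $K\geq2$. There is a holomorphic function $E(x,y)$ on $\mathbb{C}\times\{|y|>K\}$ such that
\begin{enumerate}
\item $E(k,y)=\sum_{j=0}^{k-1}\log(1-j/y)$ for every integer $1\leq k\leq K$, where $\log$ is the principal branch;
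\item $|E(x,y)|\leq6K$ whenever $|x|\leq5K$ and $|y|\geq7K$.
\end{enumerate}
\end{lem}

\begin{proof}
For $|y|>K$ and $0\leq s\leq K$, let $\ell_y(s):=\log(1-s/y)$. This is holomorphic in $y$. Let $\Delta$ be the forward difference operator in $s$, and define
\begin{equation*}
E(x,y):=\sum_{m=1}^{\lfloor K\rfloor-1}\binom{x}{m+1}\Delta^m\ell_y(0).
\end{equation*}
Newton's formula reads $\ell_y(j)=\sum_{m=0}^{j}\binom{j}{m}\Delta^m\ell_y(0)$. We sum it over $0\leq j<k$. Since $\ell_y(0)=0$ and $\sum_{j=0}^{k-1}\binom{j}{m}=\binom{k}{m+1}$, this gives (1).

For $m\geq1$, we have $\ell_y^{(m)}(s)=-(m-1)!/(y-s)^m$ and
\begin{equation*}
\Delta^m\ell_y(0)=\int_{[0,1]^m}\ell_y^{(m)}(s_1+\cdots+s_m)\,ds_1\cdots ds_m.
\end{equation*}
So if $|x|\leq5K$, $|y|\geq7K$, and $1\leq m<K$, then
\begin{equation*}
|\Delta^m\ell_y(0)|\leq\frac{(m-1)!}{(6K)^m}\quad\text{and}\quad\left|\binom{x}{m+1}\right|\leq\frac{(6K)^{m+1}}{(m+1)!}.
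\end{equation*}
Therefore $|E(x,y)|\leq6K\sum_{m\geq1}\frac{1}{m(m+1)}=6K$, which is (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
We take $h_0\geq2000$, so that $K\geq2000$ as well. Let
\begin{equation*}
U:=\{z\in\mathbb{C}:\textnormal{Re}(z)>0,\ 10^{-3}<|z|<5\}.
\end{equation*}
For $w\in\Omega$, we have $1/302<|1/w|<4$ and $\textnormal{Re}(1/w)>1/(4\cdot302^2)>2\eta$. Thus $U$ contains the closed disc of radius $\eta$ about $1/w$. Moreover, $|Ke^{hw}|\geq Ke^{h/4}\geq7K$. We may therefore define a holomorphic function on $U\times\Omega$ by
\begin{equation*}
\Psi(z,w):=\frac{1}{L}\Big(Kz(\log K+hw)+E(Kz,Ke^{hw})-\log\Gamma(Kz+1)\Big),
\end{equation*}
where $\log\Gamma$ is the branch on the right half plane that is real on the positive axis.

Stirling's formula gives $\log\Gamma(x+1)=x\log x-x+O(\log|x|)$, uniformly for $\textnormal{Re}(x)>0$ and $|x|\geq2$. Hence $\log\Gamma(Kz+1)=Kz\log K+O(K)$ for $z\in U$. Combining this with Lemma \ref{newton} (2) and $L=Kh$, we obtain $\Psi(z,w)=zw+O(1/h)$. We now fix $h_0$ so large that
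\begin{equation}\label{close}
|\Psi(z,w)-zw|\leq\eta/4\quad\text{on }U\times\Omega.
\end{equation}

Let $w\in\Omega$. If $|z-1/w|\geq\eta$, then $|zw-1|\geq\eta|w|>\eta/4$. By \eqref{close}, the function $z\mapsto\Psi(z,w)-1$ has no zero in $U$ outside the open disc $|z-1/w|<\eta$. By Rouch\'e's theorem, it has exactly one zero inside this disc, and that zero is simple. Call it $\phi(w)$. The implicit function theorem shows that $\phi$ is holomorphic, so $\phi$ is admissible.

Finally, let $(n,k)$ be a solution with $K/2<k\leq K$, and put
\begin{equation*}
z:=k/K\in U,\qquad w:=h^{-1}\log(n/K).
\end{equation*}
By \eqref{size}, $L/k-1\leq\log(n/k)\leq L/k$. Since $h\leq L/k<2h$, it follows that $h-2\leq\log(n/K)\leq2h$, and so $w\in I$. By Lemma \ref{newton} (1),
\begin{equation*}
L\,\Psi(z,w)=k\log n+\sum_{j=0}^{k-1}\log\left(1-\frac{j}{n}\right)-\log k!=\log\binom{n}{k}=L.
\end{equation*}
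Thus $\Psi(z,w)=1$, which forces $z=\phi(w)$.
\end{proof}

\section{Transcendentality}\label{trans}

In \cite{JO}, the required transcendence comes from Ax's theorem. Here the same role is played by the following quantitative statement.

\begin{prop}\label{zero}
Let $\phi$ be admissible, $K>0$, and $h\geq1$. Let $a,b$ be positive integers with $a\leq41h$, and let $P\in\mathbb{C}[x,y]$ be a nonzero polynomial with $\deg_xP<a$ and $\deg_yP<b$. Then the function
\begin{equation*}
g(w):=P\big(K\phi(w),Ke^{hw}\big)
\end{equation*}
has $O(bh)$ zeros in $I$.
\end{prop}

As in Tijdeman's work on exponential polynomials \cite{Tij}, we count zeros by comparing the size of $g$ on two sets. The comparison comes from the periodicity of the exponential. Along a long vertical segment in $\Omega$, the coordinate $y$ returns to each of its values at least $a$ times, while the coordinate $x$ keeps moving. So the values of $g$ on the segment determine $P$ by interpolation.

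Let $\Sigma:=\{1+is:0\leq s\leq300\}\subset\Omega$. We first check that $x$ does keep moving on $\Sigma$.

\begin{lem}\label{separate}
If $\phi$ is admissible, then $|\phi(w)-\phi(w')|\geq\eta|w-w'|$ for all $w,w'\in\Sigma$.
\end{lem}

\begin{proof}
The closed disc of radius $1/2$ about any point of $\Sigma$ lies in $\Omega$. By Cauchy's estimate, the derivative of $\phi(w)-1/w$ is at most $2\eta$ in absolute value on $\Sigma$. On the other hand,
\begin{equation*}
\left|\frac1w-\frac1{w'}\right|=\frac{|w-w'|}{|ww'|}\geq\frac{|w-w'|}{1+300^2}\geq3\eta|w-w'|.
\end{equation*}
The lemma follows from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{zero}]
Put $Q(z,v):=P(Kz,Ke^hv)$, so that
\begin{equation*}
g(w)=Q\big(\phi(w),e^{h(w-1)}\big),
\end{equation*}
and let $M:=\max_\Sigma|g|$.

Fix $v=e^{i\theta}$ with $0\leq\theta<2\pi$, and consider the points
\begin{equation*}
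w_m:=1+i\,\frac{\theta+2\pi m}{h},\qquad 0\leq m<a.
\end{equation*}
They lie on $\Sigma$, because $2\pi a/h\leq82\pi<300$. They all satisfy $e^{h(w_m-1)}=v$. Hence, with $z_m:=\phi(w_m)$, we have $|Q(z_m,v)|=|g(w_m)|\leq M$. Also $|z_m|\leq5$, and Lemma \ref{separate} gives $|z_m-z_l|\geq(\eta/h)|m-l|$. We apply Lemma \ref{lagrange} to $Q(\cdot,v)$ with $R=10$ and $\sigma=\eta/h$, and find
\begin{equation}\label{circle}
|Q(z,v)|\leq\frac{(20h/\eta)^{a-1}}{(a-1)!}\,M\leq e^{20h/\eta}M\qquad\text{for }|z|\leq5,\ |v|=1.
\end{equation}
Since $Q$ is not the zero polynomial, this shows that $M>0$.

For fixed $z$, the polynomial $Q(z,\cdot)$ has degree less than $b$. We apply the maximum principle to $Q(z,v)$ on $|v|\leq1$ and to $v^{-b}Q(z,v)$ on $|v|\geq1$. Then \eqref{circle} extends to
\begin{equation*}
|Q(z,v)|\leq\max\{1,|v|\}^b\,e^{20h/\eta}M\qquad\text{for }|z|\leq5,\ v\in\mathbb{C}.
\end{equation*}
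On $\Omega$, we have $|\phi(w)|\leq5$ and $|e^{h(w-1)}|\leq e^{2h}$. Consequently,
\begin{equation*}
\sup_\Omega|g|\leq e^{2bh+20h/\eta}M.
\end{equation*}
Now we use Lemma \ref{jensen} with the fixed compact set $\mathcal{C}=I\cup\Sigma$. As $\max_{\mathcal{C}}|g|\geq M$, the number of zeros of $g$ in $I$ is at most $c(\Omega,\mathcal{C})(2b+20/\eta)h=O(bh)$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

\subsection{The counting theorem and the key idea}

The main step is the following bound for lattice points on the curves of Section \ref{level}.

\begin{thm}\label{count}
Let $\phi$ be admissible, and let $1\leq h\leq K\leq e^h$. Then the set
\begin{equation*}
W:=\left\{w\in I:\big(K\phi(w),Ke^{hw}\big)\in\mathbb{Z}^2\right\}
\end{equation*}
has $O(h\log(3K/h))$ elements.
\end{thm}

The two coordinates have very different sizes, roughly $K$ and $e^{O(h)}$. We balance them by giving the auxiliary polynomial a large degree in $x$, of order $h$, and a small degree in $y$, of order $\log(3K/h)$. One such polynomial vanishes at all the lattice points, and Proposition \ref{zero} then bounds their number.

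The use of a single auxiliary curve of growing degree together with a zero estimate is familiar from the work of Masser \cite{Mas} and of Boxall and Jones \cite{BJ}. Following Feldman \cite{Fel}, we use the polynomials $\binom{x}{m}$ in place of the powers $x^m$. This replaces $\log K$ by $\log(3K/h)$, and it is the reason no factor of $\log\log t$ appears in Theorem \ref{main1}.

\begin{proof}[Proof of Theorem \ref{count}]
Put
\begin{equation*}
\lambda:=\log(3K/h)>1,\qquad a:=\lceil40h\rceil,\qquad b:=\lceil10\lambda\rceil,\qquad D:=ab\geq400.
\end{equation*}

\begin{clm}\label{curveclm}
There is a nonzero $P\in\mathbb{Q}[x,y]$ with $\deg_xP<a$ and $\deg_yP<b$ such that $P(K\phi(w),Ke^{hw})=0$ for all $w\in W$.
\end{clm}

\begin{proof}[Proof of Claim \ref{curveclm}]
Consider the $D$ functions
\begin{equation*}
f_{m,j}(w):=\binom{K\phi(w)}{m}\big(Ke^{hw}\big)^j,\qquad 0\leq m<a,\quad 0\leq j<b.
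\end{equation*}
They take integer values on $W$. The closed disc $|w-3/2|\leq6/5$ lies in $\Omega$, and the concentric disc of half the radius contains $I$.

On the larger disc, $3/10\leq\textnormal{Re}(w)\leq27/10$. Hence $|\phi(w)|\leq4$ there, and $|Ke^{hw}|\leq e^{4h}$ because $K\leq e^h$. For $|x|\leq4K$ and $m<a$,
\begin{equation*}
\left|\binom{x}{m}\right|\leq\frac{(4K+a)^m}{m!}\leq\frac{(4K+a)^a}{a!}\leq e^a\left(1+\frac{K}{10h}\right)^a\leq\left(\frac{3K}{h}\right)^a=e^{a\lambda},
\end{equation*}
where the last inequality uses $K\geq h$ and $11e/10<3$. Since $a\lambda\leq D/10$ and $4hb\leq D/10$, we conclude that $|f_{m,j}|\leq e^{D/5}$ on the larger disc.

Take any $w_1,\dots,w_D\in W$. As $D\geq400$, we have $D!\leq D^D\leq e^{D^2/10}$ and $2^{D(D-1)/2}\geq e^{D^2/3}$. By Lemma \ref{detlem},
\begin{equation*}
\left|\det\big(f_{m,j}(w_\nu)\big)\right|\leq\exp\left(\frac{D^2}{10}+\frac{D^2}{5}-\frac{D^2}{3}\right)<1.
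\end{equation*}
The determinant is an integer, so it is zero. Thus the vectors $(f_{m,j}(w))_{m,j}$, for $w\in W$, span a proper subspace of $\mathbb{Q}^D$. Choose a nonzero rational vector $(c_{m,j})$ orthogonal to this subspace, and set
\begin{equation*}
P(x,y):=\sum_{m,j}c_{m,j}\binom{x}{m}y^j.
\end{equation*}
The polynomials $\binom{x}{m}y^j$ are linearly independent, so $P\neq0$.
\end{proof}

Since $a\leq41h$, Proposition \ref{zero} applies to this $P$. It gives $\#W=O(bh)=O(h\lambda)$.
\end{proof}

\subsection{Proofs of Theorems \ref{main1} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
We may assume that some solution has $k\geq K$. Then $L/K\geq\log2$ by \eqref{size}. Also $\log(3K^2/L)>1$. So the quantity $(L/K)\log(3K^2/L)$ is at least $\log 2$, and any bounded number of solutions can be absorbed into the constant $C$. In particular, we may assume that $t$ is larger than any given absolute constant. Put $K_0:=L/\log L$.

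First, consider a solution with $k>K_0$. For large $t$, we have $k^2\geq L$, and \eqref{size} gives
\begin{equation*}
\log n\leq\log k+L/k\leq\log k+\log L\leq3\log k.
\end{equation*}
As $k$ is large, it follows that $(\log n)^{3/4}\leq\log k$. By Theorem \ref{interior} with $\varepsilon=1/12$, there are at most two such solutions.

Next, consider a solution with $K\leq k\leq K_0$. Let $K_j:=2^{-j}K_0$ and $h_j:=L/K_j$. There is $j\geq0$ with $K_j/2<k\leq K_j$, and this $j$ satisfies $K_j\geq K\geq\sqrt{L}$. For every $j\geq 0$ with $K_j\geq K$, we have
\begin{equation*}
\max\{h_0,\log K_j\}\leq\log L\leq h_j\leq K_j
\end{equation*}
when $t$ is large. Thus both Proposition \ref{model} and Theorem \ref{count} apply to the pair $(K_j,h_j)$. Distinct solutions correspond to distinct values of $w$, so the range $K_j/2<k\leq K_j$ contains $O(h_j\log(3K_j/h_j))$ solutions.

It remains to sum over $j$. The numbers $s_j:=K_j/K$ that are at least $1$ form a geometric progression of ratio $1/2$. Therefore
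\begin{equation*}
\sum_{K_j\geq K}h_j\log\frac{3K_j}{h_j}=\frac{L}{K}\sum_{s_j\geq1}\frac{1}{s_j}\left(\log\frac{3K^2}{L}+2\log s_j\right)=O\left(\frac{L}{K}\log\frac{3K^2}{L}\right).\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
A solution is determined by $k$, so at most $\sqrt{L}$ solutions have $k<\sqrt{L}$. By Theorem \ref{main2} with $K=\sqrt{L}$, there are $O(\sqrt{L})$ other solutions.
\end{proof}

\subsection{Proof of Corollary \ref{rows}}

\begin{proof}
Put $H:=\log X>1$. We may assume that $\varepsilon<1$ and that $t$ is large in terms of $\varepsilon$. If $L\leq H^2$, then $N(t;X)=O(H)$ by Theorem \ref{main1}. So suppose $L>H^2$. By \eqref{size}, every solution with $n\leq X$ has $k\geq L/H>\sqrt{L}$. Theorem \ref{main2} with $K=L/H$ gives
\begin{equation}\label{rowbound}
N(t;X)=O\big(H\log(3L/H^2)\big).
\end{equation}

If all solutions with $n\leq X$ have $k\geq\exp(H^{2/3+\varepsilon})$, then $N(t;X)\leq4$ by Theorem \ref{interior}. Otherwise, one of them has $k<\exp(H^{2/3+\varepsilon})$, and then $L\leq kH\leq H\exp(H^{2/3+\varepsilon})$. Substituting this into \eqref{rowbound}, we get $N(t;X)=O(H^{5/3+\varepsilon})$.
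\end{proof}

\section{An example}\label{example}

We close by showing that Theorem \ref{count} is optimal up to the factor $\log(3K/h)$.

\begin{exm}
Let $h$ be large, let $K$ be an integer with $h\leq K\leq e^h$, and put $r:=\lfloor h/20\rfloor$. We construct an admissible $\phi$ for which $\#W\geq r$.

Let $d:=\lfloor K/(2r)\rfloor\geq K/(4r)$. For $0\leq m<r$, set
\begin{equation*}
k_m:=K-md\in(K/2,K],\qquad u_m:=K/k_m\in[1,2).
\end{equation*}
Then $|u_m-u_l|\geq|k_m-k_l|/K\geq|m-l|/(4r)$. Define the real number $w_m$ by
\begin{equation*}
Ke^{hw_m}=\lceil Ke^{hu_m}\rceil.
\end{equation*}
We have $0\leq w_m-u_m\leq e^{-h}$. For large $h$, it follows that $w_m\in I$ and $|w_m-w_l|\geq|m-l|/(5r)$.

Let $p$ be the polynomial of degree less than $r$ with $p(w_m)=1/u_m-1/w_m$ for all $m$. These values are at most $e^{-h}$ in absolute value. By Lemma \ref{lagrange} with $R=302$ and $\sigma=1/(5r)$,
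\begin{equation*}
\sup_\Omega|p|\leq\frac{(3020r)^{r-1}}{(r-1)!}\,e^{-h}\leq(3020e)^re^{-h}\leq e^{10r-h}\leq e^{-h/2}\leq\eta.
\end{equation*}
Hence $\phi(w):=1/w+p(w)$ is admissible. Since $K\phi(w_m)=k_m$, all the points $w_m$ belong to $W$.
\end{exm}

\noindent\textbf{Remark. } In the proof of Theorem \ref{main1}, the critical range is the one where $K$ and $h$ are both of order $\sqrt{\log t}$. There the example matches Theorem \ref{count} up to a constant. Its curve does not come from binomial coefficients, so it is no evidence against Conjecture \ref{SingConj}. It does show that an exponent below $1/2$ would require more information about the solutions than Proposition \ref{model} provides.

\end{document}
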